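\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title{On the volume of cycles in closed semi-algebraic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed semi-algebraic subset of the unit cube of $\R^n$, described by polynomials whose degrees add up to at most $d$. We prove that all $k$-dimensional cycles of $X$ can be deformed, inside $X$, into one semi-algebraic set whose $k$-volume is at most $d^{n-k}$ times a power of $\log d$. The bound does not depend on the coefficients, and the exponent $n-k$ is optimal for every $k$. It follows from a deformation theorem of Federer--Fleming type which respects polynomial inequalities. We give applications to fillings, to fibres of polynomial functions and to their links at infinity.
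\end{abstract}

\maketitle

\section{Introduction}
Let $f_1,\ldots,f_s$ be real polynomials in $n$ variables whose degrees add up to at most $d$. We say that a closed set is {\it described by} these polynomials if it is obtained from the sets $\{f_i\ge 0\}$ and $\{f_i\le 0\}$ by finite unions and intersections. Let $X$ be the intersection of such a set with the cube $I^n=[0,1]^n$. For fixed $n$, the Oleinik--Petrovskii--Thom--Milnor bound (see [Mi] or [BPR]) reads:
$$\sum_k b_k(X)=O(d^n).$$
It is proved by counting the critical points of a generic linear function. Counted with indices, such points also give Euler characteristics. In [Du], Dutertre develops this for non-compact sets, for the fibres and sublevel sets of a function and for their links at infinity, and deduces a Gauss--Bonnet formula.

These results count the cycles of $X$, but they do not say how large the cycles must be. Two extreme cases of this second question are understood. By Crofton's formula, the $(n-1)$-dimensional homology of $X$ is carried by a set of volume $O(d^{n-1})$, namely the boundary of $X$. In dimension one, D'Acunto and Kurdyka [DK1, DK2] proved a bound $O(d^{n-1})$ for the geodesic diameter of a bounded algebraic set, by comparing gradient trajectories with ridge and valley lines (see also [CM]). Uniform metric bounds in subanalytic families go back to Teissier [Te] and Hardt [Ha], and their quantitative side is studied in [YC]. In the intermediate dimensions, the only explicit estimate known to us comes from triangulating $X$ and applying Crofton's formula to the skeleta. It is of the form $d^{2^{O(n)}}$.

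In this paper we find the correct exponent in every dimension. We construct compact semi-algebraic sets $X_0\subset X_1\subset\cdots\subset X_n=X$ with $\dim X_k\le k$ and:
$$\vol_k(X_k)\le c\, d^{\,n-k}(\log d)^c,\qquad c=c(n),$$
such that every map from a $k$-dimensional polyhedron to $X$ is homotopic in $X$ to a map into $X_k$ (Theorem 4.2 and Corollary 5.1). Up to the logarithm, this is the volume of the $k$-skeleton of a cubical grid of mesh $1/d$. The deformation of Federer and Fleming [FF] pushes cycles into that skeleton, but it leaves $X$. Ours also moves points by at most $1/d$, and it preserves every inequality $f_i\ge0$ and $f_i\le 0$, however thin or singular $X$ may be.

In Section 3, we cover the cube by about $d^n$ small domains, called light cells (Corollary 3.3). The boundary of a light cell has large degree, but all its polar images, for a suitable flag of linear projections, are extremely close to hypersurfaces of degree $(\log d)^{O(1)}$. The construction is inspired by the polynomial partitions of Guth and Katz [GK]. We replace the ham sandwich theorem by the isotropic position of Bourguignon, Li and Yau [BLY] and Forster [Fo], because it supplies peak polynomials. These allow us to localize the bound on the Hilbert function of a polar variety.

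In Section 4, we deform a disc inside a light cell, one coordinate at a time, and we assemble these local deformations as in the classical proof of the nerve theorem.

In Section 5, we bound the volumes of mod $2$ cycles and fillings, and we apply the theorem to the sets studied in [Du]. We also show that the exponent $n-k$ cannot be lowered (Proposition 5.4). We do not know whether the logarithmic factor can be removed.

Section 2 contains the conventions on complexity and four lemmas.

We use the following notation. The dimension $n$ is fixed, and all implied constants depend only on $n$. We write $a\lesssim b$ for $a=O(b)$ and $a\lessapprox b$ for $a\le(\log d)^{O(1)}b$. The $k$-dimensional Hausdorff measure is $\vol_k$, the closed $\theta$-neighborhood of $Z$ is $\Nb_\theta(Z)$, and $D^i$ is the closed $i$-disc. When an orthonormal frame $e_1,\ldots,e_n$ has been chosen, $\pi_j$ is the projection onto the first $j$ coordinates.

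\section{Some lemmas}
In Sections 2, 3 and 4, the proofs assume that $d$ is large in terms of $n$. Bounded sets are always understood to lie in a ball of radius $O(1)$ about the origin.

A semi-algebraic set has {\it complexity} at most $N$ if it is a Boolean combination of sign conditions on at most $N$ polynomials of degree at most $N$. The complexity of a map is that of its graph. The size of the coefficients plays no role. The following facts are standard when the number of variables is $O(1)$.

\begin{itemize}
\item[(F1)] A set defined from sets of complexity at most $N$ by a first order formula of length $O(1)$ has complexity $N^{O(1)}$. This applies to semi-algebraic choice. A cylindrical decomposition, a Whitney stratification, or a triangulation of a compact set compatible with given subsets, can be found with $N^{O(1)}$ pieces, each of complexity $N^{O(1)}$ ([BPR, Chapters 5 and 11], [Ra]).
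\item[(F2)] The sign conditions on $t$ polynomials of degree at most $D$ in $\R^m$ have altogether $O((tD)^m)$ connected components [BPR, Chapter 7].
\item[(F3)] Let $Z\subset\R^j$ be bounded, of complexity at most $N$ and of dimension at most $i$. If $Z$ lies in a ball of radius $r$, then $\vol_i(Z)\le N^{O(1)}r^i$. If $i<j$ and $\theta\le1$, then $\vol_j(\Nb_\theta(Z))\le N^{O(1)}\theta$ (see [YC], [Wo]).
\end{itemize}

We call a set or a map {\it simple} if its complexity is $\lessapprox1$, and {\it moderate} if its complexity is at most $d^{O(1)}$. Both classes are stable under $O(1)$ of the operations in (F1). When these words are applied to a family, the bounds are uniform in the family.

A number is {\it negligible} if it is at most $\exp(-c\log^2d)$ for some $c=c(n)>0$. It remains negligible when multiplied by $d^{O(1)}$. We fix the following increasing sequence of negligible numbers:
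$$\theta_m=\exp\big(-(4n)^{-m}\log^2 d\big),\qquad 0\le m\le m_0:=3n^2.$$

\begin{lemma}
Let $\dim Z\le i$ and let $g,h:Z\to\R^n$ be bounded semi-algebraic maps of complexity at most $N$, not necessarily continuous. Assume that $|g-h|\le\theta\le 1$ and that every fibre of $h$ has at most $M$ points. Then:
$$\vol_i\big(g(Z)\big)\lesssim M\vol_i\big(h(Z)\big)+N^{O(1)}\theta.$$
\end{lemma}
{\it Proof.} Let $p:\R^n\to\R^i$ be a coordinate projection. There is a compact set $\Gamma\subset\R^i$, of dimension less than $i$ and complexity $N^{O(1)}$, with the following property. Over any ball disjoint from $\Gamma$, the fibres of $pg$ are given by $N^{O(1)}$ disjoint sections, and $h$ is continuous along each of them.

Let $a$ be at distance more than $\theta$ from $\Gamma$, and let $\sigma$ be such a section over the closed ball of center $a$ and radius $\theta$. The map $ph\sigma$ moves points by at most $\theta$, so it takes the value $a$ by Brouwer's theorem. Hence $\#(pg)^{-1}(a)\le\#(ph)^{-1}(a)$. By (F3),
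$$\int_{\R^i}\#(pg)^{-1}(a)\,da\le M\vol_i\big(h(Z)\big)+N^{O(1)}\theta.$$
The sum of these integrals over all $p$ is at least $\vol_i(g(Z))$. $\hfill\Box$

\medskip
Let $Z\subset\R^j$ be a compact simple set of dimension less than $j$. We say that a unit vector $v$ is {\it regular} for $Z$ if, for every $m<m_0$, the set $\Nb_{2\theta_m}(Z)$ contains no segment of length $\theta_{m+1}/2$ parallel to $v$. Part (i) of the next lemma follows an argument of Katz and Rogers [KR].

\begin{lemma}
{\rm (i)} The unit vectors which are not regular for $Z$ form a set of negligible measure.

{\rm (ii)} If $e_j$ is regular for $Z$ and $m<m_0$, there is a bounded simple set $Z^{(m)}\subset\R^j$, with finite fibres over $\R^{j-1}$, with the following property. If $x=(x',t)\in\Nb_{\theta_m}(Z)$ and $|x'-y'|\le\theta_m$, then some point of $Z^{(m)}$ above $y'$ is within $\theta_{m+1}$ of $x$.
\end{lemma}
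{\it Proof.} (i) Fix $m$ and put $\ell=\theta_{m+1}/2$. Let $\Omega$ be the set of directions of the segments of length $\ell$ in $\Nb_{2\theta_m}(Z)$. Choose a simple map $v\mapsto x(v)$ on $\Omega$ such that $F(v,t)=x(v)+tv$ lies in $\Nb_{2\theta_m}(Z)$ for $0\le t\le\ell$. For almost every $v$, the Jacobian of $F$ is, up to sign, a monic polynomial of degree $j-1$ in $t$. The integral of its absolute value over $[0,\ell]$ is therefore $\gtrsim\ell^j$. Almost all fibres of $F$ have $\lessapprox1$ points. The area formula and (F3) give $\vol_{j-1}(\Omega)\lessapprox\theta_m\ell^{-j}\lesssim\theta_m^{3/4}$.

(ii) Let $Z^{(m)}$ be the set of endpoints of the connected components of the fibres of $\Nb_{2\theta_m}(Z)\to\R^{j-1}$. The point $(y',t)$ lies in such a component, whose length is less than $\theta_{m+1}/2$. We conclude because $\theta_m\le\theta_{m+1}/2$. $\hfill\Box$

\begin{lemma}
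Let $\Sigma\subset\R^n$ be a compact simple set of dimension at most $i<n$, and let $m+n\le m_0$. There exist an orthogonal projection $p:\R^n\to\R^i$ and a bounded simple set $E_0\subset\R^n$, on which $p$ has finite fibres, such that every $x\in\Nb_{\theta_m}(\Sigma)$ is within $\theta_{m+n}$ of a point $y\in E_0$ with $p(y)=p(x)$.
\end{lemma}
{\it Proof.} By Lemma 2.2 (i), we can choose $e_n,\ldots,e_{i+1}$ in this order so that $e_j$ is regular for $Z_j=\pi_j(\Sigma)$. Take $p=\pi_i$ and:
$$E_0=\big\{y\ \big|\ \pi_j(y)\in Z_j^{(m+j-1)}\hbox{ for all }j>i\big\}.$$
Starting from $\pi_i(y)=\pi_i(x)$, Lemma 2.2 (ii) gives the other coordinates of $y$ one by one, with $|\pi_j(y)-\pi_j(x)|\le\theta_{m+j}$. $\hfill\Box$

\begin{lemma}
{\rm (i)} Let $A$ be a random moderate subset of $\R^m$, $m\le2n$, which takes finitely many values or depends semi-algebraically on a Gaussian vector. Let $E$ be a semi-algebraic set, each point of which lies in $A$ with probability at least $1/40$. Then $E$ is covered by $\lessapprox1$ values of $A$.

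{\rm (ii)} Let $\mathcal A$ be a family of moderate open subsets of $\R^n$. Assume that for every Borel probability measure $\mu$ on $I^n$, some $A\in\mathcal A$ has $\mu(A)>1/2$. Then $I^n$ is covered by $\lessapprox1$ members of $\mathcal A$.
\end{lemma}
{\it Proof.} (i) Consider the events $\{x\in A\}$, for $x\in E$. By (F2), they have at most $t^md^{O(1)}$ traces on any set of $t$ values of $A$. So their Vapnik--Chervonenkis dimension $V$ is $O(\log d)$. By the $\varepsilon$-net theorem [HW], there is a set of $O\big((V/\varepsilon)\log(V/\varepsilon)\big)$ outcomes meeting each of these events of probability more than $\varepsilon$. Take $\varepsilon=1/50$.

(ii) Let $\mathcal K$ be the convex set of continuous functions on $I^n$ which are bounded above by a finite convex combination of indicator functions of members of $\mathcal A$. Suppose that $\mathcal K$ contains no function greater than $1/2$ everywhere. The Hahn--Banach theorem then gives a probability measure $\mu$ with $\int\phi\,d\mu\le1/2$ for all $\phi\in\mathcal K$. As the sets $A$ are open, this implies $\mu(A)\le1/2$ for all $A\in\mathcal A$, a contradiction. So some finite convex combination of the indicator functions exceeds $1/2$ on $I^n$, and (i) applies. $\hfill\Box$

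\section{Coverings by light cells}
Let $G$ be a polynomial having $0$ as a regular value. A {\it cell} of $G$ is a compact connected component $C$ of $\{G\ge0\}$. It is a manifold with boundary and need not be contractible. Given an orthonormal frame, we set, for $\emptyset\ne J\subset\{1,\ldots,n\}$ and $1\le j\le n$:
$$P_J=\{G=0,\ \partial_lG=0\hbox{ for all }l\notin J\},\qquad\Delta_j(C)=\pi_j\big(C\cap P_{\{1,\ldots,j\}}\big).$$
Thus $\Delta_j(C)$ is the set of critical values of $\pi_j$ on $\partial C$. By Ehresmann's theorem, $\pi_j:C\to\R^j$ is a locally trivial fibration over the complement of $\Delta_j(C)$, with possibly empty fibres.

\begin{definition}
A cell $C$ is light if its diameter is at most $1/d$ and if, in some orthonormal frame:
\begin{itemize}
\item[(L1)] for each $j$ there is a compact simple set $Z_j\subset\R^j$ of dimension less than $j$, such that $\Delta_j(C)\subset\Nb_{\theta_0/2}(Z_j)$ and $e_j$ is regular for $Z_j$;
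\item[(L2)] the intersection of $C$ with any compact box with edges parallel to the axes has $\lessapprox1$ connected components.
\end{itemize}
\end{definition}

\begin{proposition}
Let $g\ne0$ be a polynomial of degree $\lessapprox d$ and let $\nu$ be a probability measure on $[-1,2]^n$ with bounded density. There exist a polynomial $G$ of degree $\lessapprox d$ and a family of light cells of $G$, disjoint from $\{g=0\}$, whose union has $\nu$-measure greater than $1/2$. The implied constants do not depend on $\nu$ or on the coefficients of $g$.
\end{proposition}
{\it Proof.} Multiplying $g$ by $O(d)$ affine functions, we may assume that the components of $\{g\ne0\}$ which meet $[-1,2]^n$ have diameter at most $1/d$.

\medskip
{\it Step 1: isotropic position.} Let $r=\binom{d+n}{n}$ and let $\Phi:\R^n\to\R^r$ be given by a basis of the polynomials of degree at most $d$. Since $\nu$ has bounded density, $\int\log|q|\,d\nu$ is bounded below on the unit sphere of this space of polynomials. Hence the function $A\mapsto\int\log|A\Phi|\,d\nu$ tends to $+\infty$ at infinity in $SL_r(\R)$, and it has a minimum. After a change of basis, the minimum is attained at the identity. Put $\varphi=\Phi/|\Phi|$. Differentiating along symmetric matrices of trace zero, we find:
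\begin{equation}\label{iso}
\int\langle\varphi,z\rangle^2d\nu=\frac1r\quad\hbox{for every unit vector }z\in\R^r.
\end{equation}

{\it Step 2: the cells.} Let $\xi$ be a standard Gaussian vector in $\R^r$. If $|\varphi(x)-\varphi(y)|\ge1/10$, the polynomial $\langle\Phi,\xi\rangle$ has opposite signs at $x$ and $y$ with probability at least $1/(10\pi)$. By Lemma 2.4 (i), applied to the set of these pairs $(x,y)$, there are $\lessapprox1$ non-zero polynomials of degree at most $d$ which separate all such pairs. Let $h$ be their product with $g$.

Put $G=h^2-\delta$, where $\delta>0$ is a regular value of $h^2$ such that $\nu(\{h^2\le\delta\})\le1/10$. Its degree $D$ is $\lessapprox d$. From now on we consider only the components of $\{G\ge0\}$ which meet $[-1,2]^n$. They are cells of diameter at most $1/d$, they avoid $\{g=0\}$, and there are $O(D^n)$ of them. For each of them, fix $z_C\in\varphi(C)$. By construction:
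\begin{equation}\label{small}
|\varphi-z_C|\le1/10\quad\hbox{on }C.
\end{equation}
In particular, $\nu(C)\le2/r$ by (\ref{iso}).

By Sard's theorem, for almost every orthonormal frame, the equations of each $P_J$ have independent differentials along $P_J$. Then $P_J$ is a manifold of dimension $|J|-1$. We fix such a frame in Steps 3 and 4. We also fix an integer $L$, to be chosen in Step 5. The implied constants in Steps 3 and 4 do not depend on $L$.

\medskip
{\it Step 3: polar images.} Fix $j$, and let $B\subset\R^j$ be a ball of radius $O(1)$ about the origin containing the projections of all the cells. Put $\|q\|=\sup_B|q|$ and $\eta=\theta_0^{2nL}$. Call $C$ {\it $j$-bad} if no polynomial $q$ on $\R^j$ of degree at most $L$ satisfies $\|q\|=1$ and $|q|\le\eta$ on $\Delta_j(C)$. We claim that the union of the $j$-bad cells has measure $\lessapprox1/L$.

Take a maximal family of $j$-bad cells $C_1,\ldots,C_M$ whose vectors $z_\alpha=z_{C_\alpha}$ satisfy $|\langle z_\alpha,z_\beta\rangle|\le1/2$ for $\alpha\ne\beta$. By maximality and (\ref{small}), every $j$-bad cell lies in one of the sets $\{|\langle\varphi,z_\alpha\rangle|\ge2/5\}$. By (\ref{iso}), the union of the $j$-bad cells has measure at most $7M/r$. So we have to prove that $M\lessapprox d^n/L$.

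Since $M\le d^{O(1)}$, there is an integer $w=O(L\log^2d)$ with $M(2/3)^w\le\eta$. For polynomials $q_1,\ldots,q_M$ on $\R^j$ of degree at most $L$, consider:
$$F(x)=\sum_{\beta=1}^Mq_\beta\big(\pi_j(x)\big)\,\langle\Phi(x),z_\beta\rangle^w.$$
Suppose that $F$ vanishes on $P=P_{\{1,\ldots,j\}}$ and that the $q_\beta$ are not all zero. We may assume that $\max_\beta\|q_\beta\|=\|q_\alpha\|=1$. On $C_\alpha$ we have $\langle\varphi,z_\alpha\rangle\ge9/10$, and $|\langle\varphi,z_\beta\rangle|\le6/10$ for $\beta\ne\alpha$. Dividing the equation $F=0$ by $\langle\Phi,z_\alpha\rangle^w$, we get:
$$|q_\alpha\circ\pi_j|\le M(2/3)^w\le\eta\quad\hbox{on }P\cap C_\alpha.$$
This is impossible, because $C_\alpha$ is $j$-bad. Hence the linear map $(q_\beta)\mapsto F_{|P}$ is injective.

The set $P$ lies in a complex variety $V$ of pure dimension $j-1$ and degree at most $D^{n-j+1}$, by B\'ezout's theorem. By [Ch], the restrictions to $V$ of the polynomials of degree at most $t$ form a space of dimension at most $\deg V\cdot\binom{t+j-1}{j-1}$. Since $\deg F\le wd+L$, we obtain:
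$$M\binom{L+j}{j}\lesssim D^{n-j+1}\big(dL\log^2d\big)^{j-1}\lessapprox d^nL^{j-1}.$$
This proves the claim.

\medskip
{\it Step 4: boxes.} Let $b(C)$ be the largest number of components of the intersection of $C$ with a box. We claim that:
\begin{equation}\label{boxes}
\sum_Cb(C)\lesssim D^n.
\end{equation}
Since $\nu(C)\le2/r$, it will follow that the union of the cells with $b(C)>L$ has measure $\lessapprox1/L$.

We use Khovanskii's form of Rolle's theorem [Kh]. Let $H$ be a compact $k$-manifold contained in the union of the cells. Assume that $H$ is open in the zero set of $n-k$ polynomials of degree $O(D)$, whose differentials are independent along $H$. Choose $k$ of the coordinates, say $x_1,\ldots,x_k$. Let $\lambda(H\cap C)$ be the largest cardinality of a regular fibre of $\pi_k$ on $H\cap C$. We prove by induction on $k$ that:
\begin{equation}\label{rolle}
\sum_C\lambda(H\cap C)\lesssim D^n.
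\end{equation}
For $k=0$ this is B\'ezout's theorem. For $k>0$, let $\mathcal J$ be the Jacobian determinant of the $n-k$ equations and of $x_1,\ldots,x_k$. It has degree $O(D)$. For each $C$, the maximum is attained on an open set of values. So we can attain it at a regular value $(a',a_k)$ such that $a'$ is a regular value of $\pi_{k-1}$ on $H$. The fibre of $H\cap C$ over $a'$ is a union of circles, and on each circle the signs of $\mathcal J$ alternate at the consecutive points where $x_k=a_k$. Let $\varepsilon>0$ be a sufficiently small regular value of $\mathcal J_{|H}$, the same for all $C$. Then $H'=H\cap\{\mathcal J=\varepsilon\}$ has at least $\lambda(H\cap C)$ points in $C$ over every value close to $a'$. Hence $\lambda(H\cap C)\le\lambda(H'\cap C)$, and (\ref{rolle}) follows.

Now let $Q$ be a box. Enlarging $Q$ slightly does not decrease the number of components of $C\cap Q$, so we may take $Q$ generic. Let $K$ be such a component, and consider a face of $Q$ of least dimension which meets $K$. Assume that it is not a vertex. It lies in a subspace $\{x_J=a\}$, where $J$ is a proper subset of the indices, and $K$ meets it in a compact subset of its relative interior. Take $l\notin J$. A point of this subset where $x_l$ is minimal belongs to $P_{J\cup\{l\}}$, by the Lagrange multiplier rule. It thus lies in a regular fibre of $x_J$ on the $|J|$-dimensional manifold $P_{J\cup\{l\}}\cap C$. Since a box has $O(1)$ faces, (\ref{rolle}) gives (\ref{boxes}).

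\medskip
{\it Step 5: choice of $L$ and of the frame.} Choose $L\lessapprox1$ so that, for almost every frame, the cells which have $b(C)>L$ or are $j$-bad for some $j$ have total measure at most $1/10$.

If $C$ is not $j$-bad, choose $q$ as in Step 3 and let $Z_j$ be the boundary of $\omega=B\cap\{|q|\le\eta\}$. It is compact and simple, of dimension less than $j$. The Remez inequality of Brudnyi and Ganzburg [BG] states that:
$$\|q\|\le\big(4j\vol_j(B)/\vol_j(\omega)\big)^L\sup_\omega|q|.$$
Hence $\vol_j(\omega)\lesssim\theta_0^{2n}$, and $\omega$ contains no ball of radius $\theta_0/2$. Therefore $\Delta_j(C)\subset\omega\subset\Nb_{\theta_0/2}(Z_j)$.

Finally, take the frame at random. The set $\Delta_j(C)$ depends only on the subspace spanned by $e_1,\ldots,e_j$, and we can choose $Z_j$ as a semi-algebraic function of this subspace. Given the subspace, $e_j$ is uniformly distributed on its unit sphere. By Lemma 2.2 (i), the expected measure of the union of the cells for which some $e_j$ is not regular for $Z_j$ is negligible. So for some frame, the cells which satisfy (L1) and (L2) have total measure at least $7/10$. $\hfill\Box$

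\begin{corollary}
Let $g\ne0$ be a polynomial of degree $\lessapprox d$ and let $0<\varepsilon\le1$. There exist $\lessapprox1$ polynomials $G_t$ of degree $\lessapprox d$, and a family $\mathcal C$ of light cells of these polynomials, such that:
\begin{itemize}
\item[(i)] the interiors of the cells of $\mathcal C$ cover $I^n$, and each cell meets $I^n$;
\item[(ii)] each $C\in\mathcal C$ has a translate $C+v$, with $|v|\le\varepsilon$, which avoids $\{g=0\}$.
\end{itemize}
The implied constants do not depend on $\varepsilon$ or on the coefficients of $g$.
\end{corollary}
{\it Proof.} Let $\mu$ be a probability measure on $I^n$. Let $\nu$ be its convolution with the uniform probability measure on the ball of radius $\varepsilon$. Apply Proposition 3.2, and let $U$ be the union of the interiors of the light cells obtained. Since $\nu(U)>1/2$, there is a vector $v$ with $|v|\le\varepsilon$ and $\mu(U-v)>1/2$. The set $U-v$ is moderate, and it is a union of interiors of light cells of the polynomial $G(x+v)$. We apply Lemma 2.4 (ii) to the family of all the sets $U-v$ obtained in this way, and we discard the cells which miss $I^n$. $\hfill\Box$

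\section{The deformation theorem}
We first treat one light cell.

\begin{proposition}
Let $C$ be a light cell, $0\le i<n$ and $m+2n+1\le m_0$. Let $A\subset C$ be a compact moderate set of dimension less than $i$. Assume that $A\subset\Nb_{\theta_m}(\Sigma)$, where $\Sigma$ is a compact simple set of dimension at most $i$. Then there is a compact moderate set $S$ of dimension at most $i$, with $A\subset S\subset C$, such that:
\begin{itemize}
\item[(a)] every continuous map $u:(D^i,\partial D^i)\to(C,A)$ is homotopic in $C$, relative to $\partial D^i$, to a map into $S$;
\item[(b)] $S\subset\Nb_{\theta_{m+2n+1}}(E)$, where $E$ is a compact simple set of dimension at most $i$;
\item[(c)] $\vol_i(S)\lessapprox d^{-i}$.
\end{itemize}
\end{proposition}
{\it Proof.} We work in the frame of Definition 3.1.

\medskip
{\it Step 1: deformation into a thin set.} Put $N=\Nb_{\theta_m}(\Sigma)$ and $B_j=\Nb_{\theta_0}(Z_j)$, so that $\Delta_j(C)$ lies in the interior of $B_j$. Choose $R=O(1)$ with $C\cup N\subset[-R,R]^n$. We define compact simple sets $Y_j\subset\R^j$ containing $\pi_j(N)$, starting with $Y_0=\R^0$. Given $Y_{j-1}$, put $Y_j'=Y_{j-1}\times[-R,R]$. Triangulate $Y_j'$ compatibly with $\pi_j(N)$ and $Y_j'\cap B_j$. Let $Y_j$ be the union of these two subsets and of the $i$-skeleton.

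We claim that $Y_j\subset\Nb_{\theta_{m+j}}(\Sigma_j)$ for a compact simple set $\Sigma_j$ of dimension at most $i$. Indeed, by induction and Lemma 2.2 (ii), we can take for $\Sigma_j$ the union of $\pi_j(\Sigma)$, of the $i$-skeleton of $Y'_j$ and of the closure of $Z_j^{(m+j-1)}\cap(\Sigma_{j-1}\times\R)$.

Next we show, by induction on $j$, that $u$ can be deformed in $C$, relative to $\partial D^i$, so that $\pi_ju$ takes its values in $Y_j$. Assume this for $j-1$. Then $\pi_ju$ takes its values in $Y'_j$. The open simplices of $Y'_j\setminus Y_j$ have dimension greater than $i$. We push $\pi_ju$ off them by cellular approximation, in order of decreasing dimension. During this homotopy, a point mapped into $Y_j$ does not move. Every other point moves within the closures of these simplices, and so its path avoids $\Delta_j(C)$.

Over the complement of $\Delta_j(C)$, the fibration $\pi_j:C\to\R^j$ has a continuous path-lifting function which lifts constant paths to constant paths [Hu]. We use it to lift the homotopy on the open set where $\pi_ju\notin\Delta_j(C)$. On the open set where $\pi_ju$ lies in the interior of $B_j$, we take the constant homotopy. These two open sets cover $D^i$, and the two definitions agree on their intersection. The resulting homotopy is constant on $\partial D^i$, because $\pi_j(A)\subset Y_j$.

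We may thus assume that $u(D^i)\subset C\cap Y_n\subset\Nb_{\theta_{m+n}}(\Sigma_n)$.

\medskip
{\it Step 2: choice of sections.} Apply Lemma 2.3 to $\Sigma_n$, with $m+n$ in place of $m$. We get a projection $p$ and a set $E_0$. Put $\ell=\theta_{m+2n}$. Let $E$ be the closure of the intersection of $E_0$ with a ball of radius $2/d$ centered in $C$. Then $E$ is simple, of dimension at most $i$, and $\vol_i(E)\lessapprox d^{-i}$ by (F3). Denote by $Q(y)$ the box of center $y$ with edges of length $2\ell$, and set:
$$W=\big\{(p(y),x)\ \big|\ y\in E,\ x\in C\cap Q(y)\big\}\subset p(E)\times C.$$
This set is compact and moderate. It contains $(p(x),x)$ for every $x\in C\cap Y_n$. Therefore $u$ lifts to the map $\tilde u=(pu,u):D^i\to W$.

Take a Whitney stratification and a cylindrical decomposition of $W$. By (F1), Sard's theorem and Thom's first isotopy lemma, there is a moderate triangulation of $p(E)$ whose $(i-1)$-skeleton $\Gamma$ contains $p(A)$, and such that over each open $i$-simplex $\sigma$:
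\begin{itemize}
\item the fibres of $p_{|E}$ are finite;
\item $W$ is a trivial fibration, whose fibre is a compact polyhedron $F_\sigma$;
\item each component of $W_{|\sigma}$ contains a continuous moderate section.
\end{itemize}
Choose one such section in each component of each $W_{|\sigma}$. Let $T\subset W$ be their union, and let $T'$ be the closure of the projection of $T$ to $C$.

A finite fibre of $p_{|E}$ has $\lessapprox1$ points, because $E$ is simple. By (L2), each $F_\sigma$ has $\lessapprox1$ components. So $T$ has $\lessapprox1$ points over each point of $p(E)$. For $(a,x)\in T$, put $g(a,x)=x$, and choose semi-algebraically $h(a,x)=y\in E$ with $p(y)=a$ and $x\in Q(y)$. The fibres of $h$ have $\lessapprox1$ points, and $|g-h|$ is negligible. Lemma 2.1 gives:
\begin{equation}\label{sections}
\vol_i(T')\lessapprox d^{-i}.
\end{equation}

{\it Step 3: the set $S$.} Put $E_\Gamma=E\cap p^{-1}(\Gamma)$. It has dimension less than $i$, because $p$ has finite fibres on $E_0$ and $\dim(E\setminus E_0)<i$. Put $V=C\cap\Nb_{2n\ell}(E_\Gamma)$. Let $\Gamma'$ be obtained from $p(E)$ by removing the interior of a closed $i$-disc from each open $i$-simplex $\sigma$. If these discs are large enough, then by compactness the projection of $W_{|\Gamma'}$ to $C$ lies in $V$. In particular $A\subset V$.

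The space $W$ is obtained from $W_{|\Gamma'}$ by attaching the products $D^i\times F_\sigma$ along $\partial D^i\times F_\sigma$. It is thus a relative CW complex with cells of dimension at least $i$, and its $i$-cells are the $D^i\times\{v\}$, where $v$ is a vertex of some $F_\sigma$. Each of these is homotopic, through sections over $D^i$, to one of the chosen sections. Since $\tilde u(\partial D^i)\subset W_{|\Gamma}$, the map $\tilde u$ can be deformed, relative to $\partial D^i$, into $W_{|\Gamma'}\cup T$. Projecting to $C$, we have deformed $u$ into $V\cup T'$.

Let $S$ be the $i$-skeleton of a moderate triangulation of $V\cup T'$ compatible with $A$. Cellular approximation gives (a). Property (b) holds because $2n\ell\le\theta_{m+2n+1}$. By (F3), each coordinate projection of $V$ to $\R^i$ has negligible measure. On $S$, almost all fibres of such a projection have at most $d^{O(1)}$ points. Hence $\vol_i(S\cap V)$ is negligible, and (c) follows from (\ref{sections}). $\hfill\Box$

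\medskip
We can now prove the main result.

\begin{theorem}
For every $n$ there is a constant $c$ with the following property. Let $f_1,\ldots,f_s$ be real polynomials on $\R^n$ whose degrees add up to at most $d$, where $d\ge3$. Then there are compact semi-algebraic sets $S_0\subset S_1\subset\cdots\subset S_n=I^n$ with:
$$\dim S_k\le k,\qquad\vol_k(S_k)\le c\,d^{\,n-k}(\log d)^c,$$
such that every continuous map $u$ from a finite simplicial complex $K$ to $I^n$ admits a homotopy $u_t:K\to I^n$, with $u_0=u$, satisfying:
\begin{itemize}
\item[(i)] $u_1$ maps the $k$-skeleton of $K$ into $S_k$, for every $k$;
\item[(ii)] if $f_i(u(y))\ge0$ (resp. $\le0$), then $f_i(u_t(y))\ge0$ (resp. $\le0$) for all $t$;
\item[(iii)] $|u_t(y)-u(y)|\le1/d$ for all $y$ and $t$.
\end{itemize}
\end{theorem}
{\it Proof.} Replacing $d$ by a constant multiple, we may assume that $d$ is large, and it is enough to obtain $2/d$ in (iii). Let $\mathcal F$ consist of the non-constant polynomials among the $\pm f_i$, together with the $x_l$ and the $1-x_l$. We have to preserve the inequalities $f\ge0$, $f\in\mathcal F$. We first do so up to an error $2\delta$, where $\delta>0$ is arbitrary. No bound on complexities or volumes will depend on $\delta$.

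\medskip
{\it Step 1: a sequence of coverings.} We construct families $\mathcal C_{n-1},\ldots,\mathcal C_0$ of light cells, in this order, by Corollary 3.3. For $\mathcal C_{n-1}$, we take $g=\prod_{f\in\mathcal F}(f+\delta)$ and $\varepsilon$ very small. If $C\in\mathcal C_{n-1}$ contains a point where $f\ge0$, then $f>-\delta$ on the connected set $C+v$ of Corollary 3.3 (ii). Hence:
\begin{equation}\label{sign}
C\in\mathcal C_{n-1},\ f\in\mathcal F,\ \max_Cf\ge0\quad\Longrightarrow\quad\min_Cf\ge-2\delta.
\end{equation}

Suppose that $\mathcal C_i$ has been constructed from polynomials $G_t$. By compactness there is $\delta_i>0$ such that every $x\in I^n$ lies in a cell $C\in\mathcal C_i$ whose polynomial satisfies $G_t(x)\ge2\delta_i$. We construct $\mathcal C_{i-1}$ with $g=\prod_t(G_t-\delta_i)$, which has degree $\lessapprox d$, and with $\varepsilon$ very small. As above, this $G_t$ is positive on every cell of $\mathcal C_{i-1}$ which contains $x$. Such a cell is connected, so it lies in $C$. Thus, for every $x\in I^n$:
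\begin{equation}\label{star}
\hbox{the cells of }\mathcal C_{i-1}\hbox{ containing }x\hbox{ all lie in one cell of }\mathcal C_i.
\end{equation}

{\it Step 2: the skeleta.} Let $\mathcal T$ be the set of non-empty subsets $\tau\subset\mathcal C_0$ with at most $n$ elements, whose members have a common point in $I^n$. The set of cells of $\mathcal C_0$ containing a point has $\lessapprox1$ elements. It is constant on each connected component of a sign condition on the polynomials which define $\mathcal C_0$. By (F2):
\begin{equation}\label{nerve}
\#\mathcal T\lessapprox d^n.
\end{equation}

For $0\le i<n$ and $\tau\in\mathcal T$ with $\#\tau\le i+1$, we define a cell $C_i(\tau)\in\mathcal C_i$ which contains all the members of $\tau$. Put $C_0(\{C\})=C$. For $i>0$, the cells $C_{i-1}(\tau')$, with $\tau'\subset\tau$ and $1\le\#\tau'\le i$, have a common point in $I^n$. By (\ref{star}), we can choose $C_i(\tau)$ containing all of them.

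We then define $S_i(\tau)\subset C_i(\tau)$ by induction on $i$. We apply Proposition 4.1 with $m=i(2n+1)$ and:
$$A=\bigcup_{\tau'\subset\tau,\ 1\le\#\tau'\le i}S_{i-1}(\tau').$$
This union has $O(1)$ terms, and it is empty if $i=0$. Property (b) at the previous stage provides the set $\Sigma$. For $k<n$, let $S'_k$ be the union of all the $S_i(\tau)$ with $i\le k$. It is compact and moderate, of dimension at most $k$. By (c) and (\ref{nerve}), $\vol_k(S'_k)\lessapprox d^{n-k}$.

\medskip
{\it Step 3: the homotopy.} Subdivide $K$ so that $u$ maps the closed star of each vertex $v$ into a cell $C(v)\in\mathcal C_0$. For a simplex $\sigma$, let $\tau_\sigma$ be the set of the cells $C(v)$, where $v$ is a vertex of $\sigma$. By induction on $i<n$, we construct a homotopy $h_t$ on the $i$-skeleton, with $h_0=u$, such that for each $i$-simplex $\sigma$:
$$h_t(\sigma)\subset C_i(\tau_\sigma)\hbox{ for all }t,\qquad h_1(\sigma)\subset S_i(\tau_\sigma).$$
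When we reach $\sigma$, the homotopy is already defined on the $i$-disc $(\sigma\times\{0\})\cup(\partial\sigma\times[0,1])$. It maps this disc into $C_i(\tau_\sigma)$, and its boundary into the set $A$ used to define $S_i(\tau_\sigma)$. Property (a) gives the required extension to $\sigma\times[0,1]$.

On the simplices of dimension at least $n$, we extend $h_t$ by retracting $\sigma\times[0,1]$ onto $(\sigma\times\{0\})\cup(\partial\sigma\times[0,1])$. If $\sigma'$ is an $i$-dimensional face of $\sigma$ with $i<n$, the cell $C_i(\tau_{\sigma'})$ contains $u(\sigma)$. By (\ref{star}), it lies in a cell of $\mathcal C_{n-1}$. So for all $y$ and $t$, the points $u(y)$ and $h_t(y)$ lie in a common cell of $\mathcal C_{n-1}$. Therefore $|h_t-u|\le1/d$, and by (\ref{sign}), $f(u(y))\ge0$ implies $f(h_t(y))\ge-2\delta$ for $f\in\mathcal F$.

\medskip
{\it Step 4: removal of the error.} Fix a semi-algebraic triangulation of $[-1,2]^n$ in which the sets $\{f\ge0\}$, $f\in\mathcal F$, are subcomplexes. For $0\le\gamma<1/(n+1)$, let $\rho_\gamma$ be the map which replaces the barycentric coordinates $t_v$ by $\max(t_v-\gamma,0)$ and normalizes their sum to $1$. It preserves each closed simplex, and it tends uniformly to the identity as $\gamma\to0$. Its complexity is bounded independently of $\gamma$. If $\gamma>0$, it maps a neighborhood of each subcomplex into that subcomplex.

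Choose $\gamma>0$ so small that the maps $\rho_{t\gamma}$, $0\le t\le1$, move points by at most $1/d$, and that:
$$\vol_k\big(\rho_\gamma(S'_k)\big)\lesssim\vol_k(S'_k)+1.$$
Lemma 2.1 allows this with $\gamma$ independent of $\delta$, since the complexity of $S'_k$ is bounded independently of $\delta$. Then choose $\delta$ so small that $\rho_\gamma$ maps $\{f\ge-2\delta\}$ into $\{f\ge0\}$ for every $f\in\mathcal F$.

Put $S_k=\rho_\gamma(S'_k)$ for $k<n$. These sets lie in $I^n$ by (\ref{sign}) and (\ref{star}). The homotopy $\rho_{t\gamma}\circ u$, followed by $\rho_\gamma\circ h_t$, has the required properties. $\hfill\Box$

\section{Application to cycles, fibres and links at infinity}
We keep the notation of Theorem 4.2. Let $A\subset X$ be the intersections with $I^n$ of two closed sets described by $f_1,\ldots,f_s$, and put $X_k=X\cap S_k$.

\begin{corollary}
Every continuous map from a compact $k$-dimensional polyhedron to $X$ is homotopic in $X$ to a map into $X_k$. For any coefficients, the map:
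$$H_k(X_k,A\cap X_k)\longrightarrow H_k(X,A)$$
is surjective. Every class in $H_k(X,A;\mathbb Z/2)$ is represented by a semi-algebraic chain of volume at most $c\,d^{n-k}(\log d)^c$.
\end{corollary}
{\it Proof.} By Theorem 4.2 (ii), a point mapped into $X$ or into $A$ stays there during the homotopy. This gives the first assertion. For the second, apply the theorem to a triangulation $u:K\to X$ in which $A$ is a subcomplex, and recall that every class of degree $k$ comes from the $k$-skeleton. Finally, a simplicial $k$-chain mod $2$ in a triangulation of $X_k$ uses each simplex at most once. $\hfill\Box$

\medskip
With integer coefficients, the corollary bounds the volume of the support of a representative. We make no claim about its multiplicities.

\begin{corollary}
Assume that $\dim A\le k-1$. A mod $2$ cycle of dimension $k-1$ in $A$ which bounds in $X$ is the boundary of a semi-algebraic chain in $X$ of volume at most $c\,d^{n-k}(\log d)^c$.
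\end{corollary}
{\it Proof.} The class of the cycle is the boundary of a class in $H_k(X,A;\mathbb Z/2)$, to which we apply Corollary 5.1. Since $\dim A\le k-1$, homologous simplicial $(k-1)$-cycles of $A$ are equal. $\hfill\Box$

\medskip
Now let $Y\subset\R^n$ be a closed set described by $f_1,\ldots,f_s$, and let $f$ be a polynomial of degree at most $d$. Denote by $B_R^n$ and $S_R^{n-1}$ the ball and the sphere of radius $R$ about the origin.

\begin{corollary}
For all $\alpha\in\R$, $R>0$ and $0\le k\le n$, there is a compact semi-algebraic set $S$ of dimension at most $k$, with:
$$\vol_k(S)\le c'R^kd^{\,n-k}(\log d)^{c'},\qquad c'=c'(n),$$
such that $H_k(Z\cap S)\to H_k(Z)$ is surjective for each of the sets:
$$Z=Y\cap\{f*\alpha\}\cap B^n_R,\qquad Z=Y\cap\{f*\alpha\}\cap S_R^{n-1},\qquad *\in\{\le,=,\ge\}.$$
\end{corollary}
{\it Proof.} Add $f-\alpha$ and $|x|^2-R^2$ to the list of polynomials, identify $[-R,R]^n$ with $I^n$, and apply Corollary 5.1. $\hfill\Box$

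\medskip
For large $R$, the sets in the first family are deformation retracts of the sets $Y\cap\{f*\alpha\}$, and those in the second are their links at infinity. These are the spaces whose Euler characteristics are computed in [Du]. If $f(0)=0$, the case $0<|\alpha|\ll R\ll1$ covers the real Milnor fibres of $f$ on $Y$.

We finish with the optimality of the exponent.

\begin{proposition}
Let $0\le k<n$ and let $d$ be large. There exist a polynomial $F$ of degree at most $d$, such that $X=\{F\le0\}$ is a smooth compact domain in $I^n$, and a class in $H_k(X;\mathbb Z/2)$ all of whose semi-algebraic representatives have volume $\gtrsim d^{n-k}$.
\end{proposition}
{\it Proof.} Move the origin to the center of the cube. Let $m=\lfloor d/4\rfloor$ and choose distinct numbers $a_1,\ldots,a_m$ in $[1/8,1/4]$. The $n-k$ equations:
$$\prod_{t=1}^m\big(x_1^2+\cdots+x_{k+1}^2-a_t^2\big)=0,\qquad\prod_{t=1}^m(x_l-a_t)=0\quad(l>k+1),$$
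define a disjoint union $M$ of $m^{n-k}$ round $k$-spheres of radius at least $1/8$. Let $F$ be the sum of the squares of the left-hand sides, minus a small positive regular value. Then $X$ is a thin neighborhood of $M$, and the nearest point projection $X\to M$ is locally $2$-Lipschitz. It maps the support of any cycle homologous to $M$ onto $M$. So this cycle has volume at least $2^{-k}\vol_k(M)\gtrsim d^{n-k}$. $\hfill\Box$

\end{document}
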